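# Adaptive Metrics for Linear Systems in Arbitrary Norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many matrix–vector products are needed to solve an $n\times n$ linear system whose condition number $\kappa$ is measured in arbitrary norms. We give a randomized method that uses $\kappa\,\mathrm{polylog}(n)$ products to find two Euclidean metrics in which the condition number is at most $(1+\gamma)\kappa$, for any fixed $\gamma>0$. After this set-up phase, the Euclidean bound of order $\kappa\log(1/\varepsilon)$ holds in every pair of norms. For positive definite systems, the accelerated bound of order $\sqrt\kappa\log(1/\varepsilon)$ holds in every norm. Both results require randomization. Deterministic methods can need $n^{\Omega(1)}$ products for $\kappa=100$, and they need $\Omega(\kappa\log(1/\varepsilon))$ products for positive definite systems.

## 1 Introduction

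Since the conjugate gradient method of Hestenes and Stiefel [12], the cost of iterative linear solvers has been expressed through the Euclidean condition number $\kappa$. Relative accuracy $\varepsilon$ takes $O(\kappa\log(1/\varepsilon))$ products with the matrix and its transpose. For a positive definite matrix it takes $O(\sqrt\kappa\log(1/\varepsilon))$ products [10]. Neither bound can be improved, even with randomization [7, 21].

Often, however, the available stability estimate is not Euclidean. Maximum principles bound an inverse in $\ell_\infty$, Markov operators are naturally measured in $\ell_1$, and maps on matrices are often controlled in the spectral or nuclear norm. Replacing such norms by their John ellipsoids can multiply the condition number by $n$. The resulting bound is no better than reading the matrix column by column.

For a few particular norms, methods of mirror descent type avoid this loss. For arbitrary norms we know of no earlier bound below $n$, even when $\kappa$ is constant. In the positive definite case, steepest descent works in every norm, but it takes order $\kappa$ rather than $\sqrt\kappa$ steps. The usual acceleration arguments need a good distance-generating function, which a general norm does not have. This leaves open whether the two classical bounds are specific to Euclidean geometry.

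In this paper, we show that they are not. Our method maintains a Euclidean metric $P$ on the solution space and another on the data space. In simplified form, one update reads
$$
y=\sqrt\omega\,u+\sqrt{1-\omega}\,v,\qquad P\leftarrow P^{1/2}\exp(\eta S(y))P^{1/2}.
$$
Here $u$ and $v$ are Gaussian vectors concentrated on the large and the small singular values, and $\omega$ is uniform in $[0,1]$. The matrix $S(y)$ is an integral of Hessians of Moreau envelopes of the given norm. If the current metrics are worse than the given norms, then the norms distinguish large from small singular vectors. The Hessian turns this nonlinear information into a linear correction of the metric.

Section 2 reviews earlier work and lists our contributions. Section 3 fixes the model. Section 4 presents the algorithm and its guarantees, and Section 5 treats deterministic methods. Section 6 concludes. The appendix contains the proofs.

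## 2 Related work

**Matrix–vector complexity.** Deterministic lower bounds in the Euclidean setting go back to Nemirovski and Yudin [18]. Dereziński, Epperly and Meyer [7] proved the bounds $\Omega(\kappa\log(1/\varepsilon))$ and $\Omega(\sqrt\kappa\log(1/\varepsilon))$ for randomized methods in large dimension; see also Shamir [21]. They also showed that without the transpose $\Omega(n)$ products are needed even for $\kappa=1$.

**Non-Euclidean first-order methods.** Smoothing [19] and mirror prox [17] apply when the relevant norms admit strongly convex functions of small range. Area convexity [23] covers $\ell_\infty$ regression. Sherman [22] works with condition numbers between normed spaces and composes crude solvers into accurate ones, but the crude solver must be supplied for the norms at hand. For general smooth convex functions, non-Euclidean geometry can rule out acceleration [11]. Loginov et al. [16] obtain faster rates for quadratics on $\ell_p$ balls, $p<2$, by learning curvature.

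**Learning preconditioners.** Jambulapati et al. [13] recover a nearly optimal preconditioner from a known dictionary of matrices. Doğan, Ergür and Tsigaridas [8] treat optimal preconditioning as a geodesically convex problem. Our multiplicative update follows the pattern of matrix multiplicative weights [1], and our moving thresholds follow the barrier method of [3].

**Variable preconditioning.** Flexible conjugate gradient methods allow nonlinear preconditioners [2]. Knyazev and Lashuk [15] showed that, with a variable preconditioner, they can be as slow as steepest descent.

**Geometry of Banach spaces.** The Moreau envelopes below are the quadratic $K$-functionals of real interpolation [5]. Linearizing by the Gaussian projection is the idea behind the $\ell$-ellipsoid [9], and we use Pisier's bound on this projection [20]. The norms in our lower bounds resemble the James tree norm [14].

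### 2.1 Contribution

**Euclidean complexity in every norm.** A condition number $\kappa$ in any pair of norms can be converted into a Euclidean condition number $(1+\gamma)\kappa$ with $\kappa\,\mathrm{polylog}(n)$ products (Theorem 5). For constant $\kappa$ and $\varepsilon$, the cost of solving the system drops from $n$ to $\mathrm{polylog}(n)$.

**Acceleration in every norm.** For positive definite systems, the dependence on the condition number improves from $\kappa$ to $\sqrt\kappa$ (Corollary 7). This extends to composite quadratic problems and to nonlinear preconditioners.

**Necessity of randomization.** Both statements fail for deterministic methods. For general systems the gap is exponential (Theorem 13).

**Relation to [13].** That work assumes that a good preconditioner lies in the cone of a given dictionary. We assume no such family. The only prior information is the pair of norms, which may be far from every Euclidean norm.

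## 3 The Problem

We write $|\cdot|$ for the Euclidean norm of a vector and the spectral norm of a matrix. The Frobenius and trace norms are $\|\cdot\|_F$ and $\|\cdot\|_{\rm tr}$. The symbols $g,g_1,g_2$ denote independent standard Gaussian vectors in $\mathbb R^n$.

We want to solve $Ax=b$ for an unknown $A\in\mathbb R^{n\times n}$.

**Assumption 1.** Two norms $\|\cdot\|_X,\|\cdot\|_Y$ on $\mathbb R^n$ and a number $\kappa\ge1$ are known, and
$$
\|x\|_X\le\|Ax\|_Y\le\kappa\|x\|_X\qquad\text{for all }x\in\mathbb R^n. \tag{1}
$$
The matrix is accessed only through products $z\mapsto Az$ and $z\mapsto A^\top z$.

**Remark 2.** As is usual in oracle complexity, we count only products. Computations with the known norms are exact and free. Any known pair of bounds on $A$ and $A^{-1}$ can be rescaled to (1). Since $n$ products determine $A$, we assume $\kappa\le n$.

By John's theorem there are positive definite $P_0,Q_0$ with
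$$
x^\top P_0x\le\|x\|_X^2\le n\,x^\top P_0x,\qquad x^\top Q_0x\le\|x\|_Y^2\le n\,x^\top Q_0x .
$$
For positive definite $P,Q$, put $\tilde A=Q^{1/2}AP^{-1/2}$ and let $\sigma_1,\dots,\sigma_n$ be its singular values. We call $\|P^{-1/2}\cdot\|_X$ and $\|Q^{-1/2}\cdot\|_Y$ the *whitened norms*. The matrix $\tilde A$ satisfies (1) with respect to them.

## 4 The Adaptive Metric Algorithm

Fix $\gamma\in(0,1]$ and let $N=C_0n/\gamma$, where $C_0$ is a sufficiently large absolute constant. Put
$$
\ell=20\log N,\quad \delta=\frac{\gamma}{200\ell},\quad p=2\Big\lceil\frac{\ell}{2\delta}\Big\rceil,\quad \eta=\frac{\gamma}{5000p\ell^2},\quad \rho=\frac{\eta\gamma}{320\ell},\quad \tau=N^{-5}.
$$
Let $K=C_1\log(n+1)\ge1$ be Pisier's constant from Section A.

### 4.1 The Update Step

For a norm $\|\cdot\|$ and $s\in\mathbb R$, define
$$
m_s(x)=\min_a\ e^{-2s}\|a\|^2+|x-a|^2,\qquad j(x)=\int_{-\ell}^{\ell}\Big(m_s(x)-\tfrac12|x|^2\Big)\,ds,
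$$
and
$$
S(y)=\tfrac12\nabla^2_y\,\mathbb E\,j(y+\tau g).
$$
The matrix $S(y)$ is symmetric and $|S(y)|\le\ell$.

**Example 3.** If $\|x\|^2=x^\top Rx$, then
$$
S(y)=\tfrac12\log(R+e^{-2\ell}I)-\tfrac12\log(I+e^{-2\ell}R).
$$
Thus $S$ is essentially $\frac12\log R$, and $S=0$ for $R=I$. For a general norm, $S(y)$ plays the role of this logarithm near $y$.

Given thresholds $\Lambda>\lambda\ge0$, define the filters
$$
h_+(\beta)=(\beta/\Lambda^2)^p,\qquad h_-(\beta)=\frac{\lambda^{2p}}{\lambda^{2p}+\beta^p}.
$$
For $\lambda>0$, let $q$ be the polynomial from Lemma 14, which satisfies $|q-\sqrt{h_-}|\le N^{-11}$ on $[0,4\Lambda^2]$. For $\lambda=0$, put $q=h_-=0$. One *update step* is the following.

1. Choose the side $X$ or $Y$ by a fair coin. Put $B=\tilde A^\top\tilde A$ on side $X$ and $B=\tilde A\tilde A^\top$ on side $Y$.
2. Draw $\omega$ uniformly from $[0,1]$ and compute
$$y=\sqrt\omega\,(B/\Lambda^2)^{p/2}g_1+\sqrt{1-\omega}\;q(B)g_2 .$$
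3. If $|y|^2>N^5$, do nothing. Otherwise form $S(y)$ for the whitened norm of the chosen side. On side $X$, replace $P$ by $P^{1/2}e^{\eta S(y)}P^{1/2}$. On side $Y$, replace $Q$ by $Q^{1/2}e^{\eta S(y)}Q^{1/2}$.

Only item 2 uses products with $A$ and $A^\top$.

### 4.2 The Algorithm

> **Algorithm 4 (Adaptive metrics).**
> - *Initialization:* $P=P_0$, $Q=Q_0$, $\Lambda=2\kappa\sqrt n$, $\lambda=0$.
> - *Stage 1:* While $\Lambda>\kappa e^{\gamma/4}$, perform an update step and set $\Lambda\leftarrow\max\{e^{-\rho/(2p)}\Lambda,\ \kappa e^{\gamma/4}\}$.
> - *Stage 2:* Set $\lambda=e^{-\gamma/4}/K$ and perform $\lceil\ell/\rho\rceil$ update steps.
> - *Stage 3:* While $\lambda<e^{-\gamma/4}$, perform an update step and set $\lambda\leftarrow\min\{e^{\rho/(2p)}\lambda,\ e^{-\gamma/4}\}$.
> - *Output:* $P$ and $Q$.

Stage 1 lowers the large singular values. Stage 2 raises the small ones to within a logarithmic factor of their target, and Stage 3 removes that factor.

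### 4.3 Complexity for General Systems

Write $\mathcal L=\gamma^{-5}\log^{12}(2n/\gamma)$. All constants in $O(\cdot)$ are absolute.

**Theorem 5.** *Under Assumption 1, Algorithm 4 uses $O(\kappa\mathcal L)$ products. With probability at least $1-1/(10n)$, all singular values of $Q^{1/2}AP^{-1/2}$ lie in $[e^{-\gamma/4-\delta},\kappa e^{\gamma/4}]$. In particular, its Euclidean condition number is at most $(1+\gamma)\kappa$.*

See Section B.4 for the proof.

**Corollary 6.** *Under Assumption 1, for $\varepsilon\in(0,1)$, a randomized algorithm using*
$$
(1+\gamma)\,\kappa\log(1/\varepsilon)+O(\kappa\mathcal L)
$$
*products returns, with probability at least $1-1/(10n)$, a vector $x$ with*
$$
\|x-A^{-1}b\|_X\le\varepsilon\|A^{-1}b\|_X\qquad\text{and}\qquad\|Ax-b\|_Y\le\varepsilon\|b\|_Y .
$$

See Section B.5 for the proof. By [7], order $\kappa\log(1/\varepsilon)$ is necessary already for Euclidean norms.

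### 4.4 Relation to Accelerated Methods

**Corollary 7.** *Let $\|\cdot\|$ be a known norm, and let $H$ be symmetric with*
$$
\|x\|^2\le x^\top Hx\le\kappa\|x\|^2\qquad\text{for all }x. \tag{2}
$$
*With $O(\sqrt\kappa\,\mathcal L)$ products and probability at least $1-1/(10n)$, one can find $P\succ0$ and $\mu>0$ with $\mu P\preceq H\preceq(1+\gamma)^2\kappa\mu P$. Each system $Hx=b$ is then solved to relative error $\varepsilon$ in the norm $\|x\|_H=(x^\top Hx)^{1/2}$ with $\lceil\frac{1+\gamma}{2}\sqrt\kappa\log(2/\varepsilon)\rceil$ further products.*

This is also proved in Section B.5.

**Remark 8 (Composite problems).** Let $\psi$ be a known proper, closed, convex function, and consider minimizing $\frac12x^\top Hx-b^\top x+\psi(x)$. By [4, Theorem 4.4] and strong convexity, FISTA in the metric $P$ halves the $P$-distance to the minimizer in $O(\sqrt\kappa)$ steps. With restarts, the distance in $\|\cdot\|$ is reduced by a factor $\varepsilon$ after $O(\sqrt\kappa(\mathcal L+\log(1/\varepsilon)))$ products in total.

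**Remark 9 (Nonlinear preconditioners).** Suppose a known map $\mathcal B$ satisfies $\|H^{-1}r-\mathcal B(r)\|_H\le\theta\|H^{-1}r\|_H$ for all $r$, with $\theta<1$. By Cauchy–Schwarz, $r^\top\mathcal B(r)/(r^\top H^{-1}r)\in[1-\theta,1+\theta]$. Hence
$$
\|x\|=\sqrt{1-\theta}\ \sup_{r\ne0}\frac{|r^\top x|}{\sqrt{r^\top\mathcal B(r)}}
$$
is a norm satisfying (2) with $\kappa=(1+\theta)/(1-\theta)$. Corollary 7 therefore gives the square-root rate. This does not conflict with [15], because here $\mathcal B$ is fixed and may be evaluated freely.

### 4.5 Convergence Analysis

The first ingredient says that the metrics stay within a polynomial factor of the given norms. Call a norm *balanced* if $N^{-37}|x|^2\le\|x\|^2\le N^{38}|x|^2$ for all $x$.

**Lemma 10.** *In every run of Algorithm 4, both whitened norms are balanced at all times. Consequently $\sigma_i^2\ge N^{-75}\ge e^{-4\ell}$ for all $i$.*

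See Section B.1 for the proof.

The second ingredient compares two norms on the same Gaussian vector. For $\Sigma\succeq0$, put $J(\Sigma)=\mathbb E\,j(\Sigma^{1/2}g)$. An index on $J$ or $m_s$ names the norm that is used.

**Lemma 11.** *Let $\|\cdot\|_{(1)},\|\cdot\|_{(2)}$ be balanced norms. Let $T=\mathrm{diag}(t_i)\succ0$ satisfy $\|Tx\|_{(1)}\le e^c\|x\|_{(2)}$ for all $x$, where $|c|+\log K\le\ell$. Let $D=\mathrm{diag}(d_i)$, where $d_i>0$ if $t_i\ge1$, $d_i=0$ if $t_i<1$, and $d_i\ge d_k$ whenever $t_i>t_k$. Then:*

*(i) If $\max_it_i\le e^{2\delta}$, then $J_1(D^2)-J_2(D^2)\le(c+16\ell\delta+2N^{-2})\operatorname{tr}D^2$.*

*(ii) In all cases, $J_1(D^2)-J_2(D^2)\le(c+\log K+2N^{-2})\operatorname{tr}D^2$.*

See Section B.2 for the proof. Part (i) is ordinary interpolation and applies to extreme singular values. Part (ii) is needed in Stage 2, where the smallest singular values are too small to be isolated by a polynomial of affordable degree.

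Progress is measured by the potential
$$
\Phi=\sum_{i=1}^nF(\sigma_i^2),\qquad F(\beta)=(\beta/\Lambda^2)^p+\log\big(1+(\lambda^2/\beta)^p\big).
$$

**Proposition 12.** *Consider an update step of Algorithm 4 that starts with $\Phi\le N^3$. If the step belongs to Stage 3, assume also $\Phi\le1$. Let $\Phi'$ be the potential after the step, with unchanged thresholds. Then, conditionally on the past,*
$$
\mathbb E\,\Phi'\le(1-\rho)\Phi+N^{-8}.
$$

See Section B.3 for the proof.

## 5 Deterministic Methods

**Theorem 13.** *There are absolute constants $c,C>0$ with the following properties.*

*(i) For infinitely many $n$, there are a norm on $\mathbb R^n$ and a vector $b$ such that the following holds. Any deterministic algorithm that achieves $\|x-A^{-1}b\|<\frac13\|A^{-1}b\|$ for all $A$ satisfying (1), with $X=Y$ and $\kappa=100$, needs at least $n^c$ products.*

*(ii) For $\kappa\ge32$ and $\varepsilon\in(0,\frac12]$, there are $n\le(\kappa\log(1/\varepsilon))^C$, a norm on $\mathbb R^n$ and a vector $b$ such that the following holds. Any deterministic algorithm that achieves $\|x-H^{-1}b\|_H\le\varepsilon\|H^{-1}b\|_H$ for all $H$ satisfying (2) needs at least $\frac{\kappa}{32}\log(1/\varepsilon)-1$ products.*

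See Section B.6 for the proof. Corollary 6 solves the problem in (i) with $O(\log^{12}n)$ products. Steepest descent in the given norm contracts the objective gap by $1-1/\kappa$ per step. So (ii) shows that its order of complexity is optimal among deterministic methods for general norms.

## 6 Conclusion

For randomized matrix–vector algorithms, a condition number in arbitrary norms is as useful as a Euclidean one, up to a polylogarithmic set-up factor. This holds for general systems and, with the square-root rate, for positive definite systems. For deterministic algorithms it fails in both cases.

Our results concern the number of products. We make no claim about arithmetic cost, and the metrics are dense in general. The exponent in $\mathcal L$ has not been optimized. The best dependence on $\log n$, and the case of rectangular matrices, remain open.

## A Preliminaries

**Moreau envelopes.** Let $a_s(x)$ be the minimizer in the definition of $m_s$. Then $\nabla m_s(x)=2(x-a_s(x))$ is Lipschitz, and $0\preceq\nabla^2m_s\preceq2I$ almost everywhere. Comparison with $a=0$ gives $\|a_s(x)\|\le e^s|x|$. The optimality condition gives $\|x-a_s(x)\|_*=e^{-2s}\|a_s(x)\|\le e^{-s}|x|$, where $\|\cdot\|_*$ is the dual norm.

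**Gaussian interpolation** [25, Section 7.2]. Let $u\sim\mathcal N(0,\Sigma_1)$ and $v\sim\mathcal N(0,\Sigma_0)$ be independent, and let $f\in C^2$ have a bounded Hessian. Then
$$
\mathbb Ef(u)-\mathbb Ef(v)=\tfrac12\int_0^1\mathbb E\operatorname{tr}\!\big[\nabla^2f(\sqrt\omega\,u+\sqrt{1-\omega}\,v)(\Sigma_1-\Sigma_0)\big]\,d\omega. \tag{3}
$$
After mollification, (3) shows that $\Sigma\mapsto\mathbb E\,m_s(\Sigma^{1/2}g)$ is $1$-Lipschitz in the trace norm, and that $J$ is $\ell$-Lipschitz.

**Pisier's theorem** [20, Theorem 2.5]. There is an absolute constant $C_1$ with the following property. Let $\nu$ be a norm on $\mathbb R^n$, let $f:\mathbb R^n\to\mathbb R^n$ be square integrable for the Gaussian measure, and put $Z=\mathbb E[f(g)g^\top]$. Then, with $K=C_1\log(n+1)$,
$$
\mathbb E\,\nu(Zg)^2\le K^2\,\mathbb E\,\nu(f(g))^2. \tag{4}
$$

**Chebyshev iteration** [10]. Suppose a positive definite matrix has its spectrum in a known interval with endpoint ratio at most $r^2$. Then $k$ steps reduce the error by the factor $2e^{-2k/r}$, in both the Euclidean and the energy norm.

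**Lemma 14.** *If $1\le\Lambda/\lambda\le N^2$, there is a polynomial $q$ of degree $O(p\ell\Lambda/\lambda)$ with $|q-\sqrt{h_-}|\le N^{-11}$ on $[0,4\Lambda^2]$.*

*Proof.* Consider $\sigma$ in the strip $|\operatorname{Im}\sigma|\le\lambda/(4p)$. Either $|\sigma|\le\lambda/2$, or one of $\pm\sigma$ has argument of modulus at most $\pi/(4p)$. In both cases $\operatorname{Re}(1+(\sigma/\lambda)^{2p})\ge3/4$. So the even function $(1+(\sigma/\lambda)^{2p})^{-1/2}$ is holomorphic and bounded by $2$ in the strip.

The strip contains the Bernstein ellipse of $[-2\Lambda,2\Lambda]$ with parameter $1+\theta$, where $\theta=\lambda/(8p\Lambda)$. By [24, Theorem 8.2], the Chebyshev truncation of degree $k$ has error at most $4\theta^{-1}(1+\theta)^{-k}$. It is a polynomial in $\sigma^2$, and $k=O(\ell/\theta)$ suffices. ∎

**Lemma 15.** *Let $B\succ0$ and $w=\operatorname{tr}(h_++h_-)(B)$. For symmetric $E$ with $|E|\le1/(4p)$,*
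$$
\operatorname{tr}F\big(B^{1/2}(I+E)B^{1/2}\big)\le\operatorname{tr}F(B)+p\operatorname{tr}\big[E\,(h_+-h_-)(B)\big]+16p^2|E|^2w .
$$

*Proof.* Put $V=B^{1/2}EB^{1/2}$, $B_t=B+tV$ and $\phi(t)=\operatorname{tr}F(B_t)$ for $t\in[0,1]$. Since $\beta F'(\beta)=p(h_+-h_-)(\beta)$, the linear term in the claim is $\phi'(0)$.

Let $\beta_i$ be the eigenvalues of $B_t$, and put $\tilde E=B_t^{-1/2}VB_t^{-1/2}$, so that $|\tilde E|\le2|E|$. In an eigenbasis of $B_t$, the Daleckii–Krein formula [6, Section V.3] gives
$$
\phi''(t)=\sum_{i,k}\beta_i\beta_k\,\frac{F'(\beta_i)-F'(\beta_k)}{\beta_i-\beta_k}\,\tilde E_{ik}^2 ,
$$
with the derivative in place of the quotient when $\beta_i=\beta_k$.

Each $h\in\{h_+,h_-\}$ is monotone and satisfies $|\beta h'|\le ph$. For $\beta_i<\beta_k$, this gives
$$
|h(\beta_i)-h(\beta_k)|\le p\max\{h(\beta_i),h(\beta_k)\}\,(\beta_k-\beta_i)/\beta_i .
$$
Therefore
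$$
\frac{|\beta_kh(\beta_i)-\beta_ih(\beta_k)|}{\beta_k-\beta_i}\le h(\beta_i)+\beta_i\frac{|h(\beta_i)-h(\beta_k)|}{\beta_k-\beta_i}\le2p\big(h(\beta_i)+h(\beta_k)\big).
$$
Summing, we get $\phi''(t)\le16p^2|E|^2\operatorname{tr}(h_++h_-)(B_t)$. The eigenvalues of $B_t$ are within factors $1\pm1/(4p)$ of those of $B$, so the last trace is at most $2w$. Taylor's formula completes the proof. ∎

## B Proofs

### B.1 Proof of Lemma 10

We show by induction that $N^{-37}P_0\preceq P\preceq N^{37}P_0$. The argument for $Q$ is the same, and these bounds imply that the whitened norms are balanced.

Put $R=P^{-1/2}P_0P^{-1/2}$. The whitened norm satisfies $x^\top Rx\le\|x\|^2\le n\,x^\top Rx$. Let $|y|^2\le N^5$, $x=y+\tau g$ and $W_s=\frac12\nabla_y^2\,\mathbb E\,m_s(y+\tau g)$. Then $0\preceq W_s\preceq I$ and $S(y)=\int_{-\ell}^\ell(W_s-\frac12I)\,ds$. Gaussian integration by parts gives
$$
W_s=\tau^{-1}\mathbb E[(x-a_s(x))g^\top],\qquad I-W_s=\tau^{-1}\mathbb E[a_s(x)g^\top].
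$$
For a vector $d$ and a unit vector $z$, the bounds on $a_s$ and Cauchy–Schwarz yield
$$
|d^\top W_sz|\le e^{-s}\|d\|\,(|y|^2/\tau^2+n)^{1/2},\qquad|d^\top(I-W_s)z|\le e^{s}\|d\|_*\,(|y|^2/\tau^2+n)^{1/2}.
$$
Since $n(|y|^2/\tau^2+n)\le N^{17}$, we obtain
$$
W_s^2\preceq N^{17}e^{-2s}R,\qquad(I-W_s)^2\preceq N^{17}e^{2s}R^{-1}.
$$

Use $W_s-\frac12I\preceq\frac12I$ on $[-\ell,-\ell/2]$, and $W_s-\frac12I\preceq W_s^2-\frac14I$ on $[-\ell/2,\ell]$. As $e^\ell=N^{20}$, this and the symmetric argument for $I-W_s$ give
$$
S\preceq-\tfrac\ell8I+\tfrac12N^{37}R,\qquad-S\preceq-\tfrac\ell8I+\tfrac12N^{37}R^{-1}.
$$
The induction hypothesis gives $I\preceq N^{37}R$. Since $\eta\ell\le1/16$ and $\ell\ge8$,
$$
e^{\eta S}\preceq I+\eta S+\eta^2\ell^2I\preceq\big(1-\tfrac{\eta\ell}{16}\big)I+\tfrac\eta2N^{37}R\preceq N^{37}R .
$$
In the same way, $e^{-\eta S}\preceq N^{37}R^{-1}$. These are the required bounds for the new $P$.

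Finally, (1) for the whitened norms gives $|\tilde Ax|^2\ge N^{-75}|x|^2$. ∎

### B.2 Proof of Lemma 11

Put $w=\operatorname{tr}D^2$. A balanced norm satisfies $0\le m_s(x)\le N^{38}e^{-2s}|x|^2$ and $0\le|x|^2-m_s(x)\le N^{37}e^{2s}|x|^2$. Hence, for $s_0\le-\ell$ and $s_1\ge\ell$,
$$
\Big|\int_{s_0}^{s_1}m_s(x)\,ds-j(x)+s_0|x|^2\Big|\le N^{-2}|x|^2. \tag{5}
$$
Suppose that $|c'|\le\ell$, $\xi\ge0$, and
$$
\mathbb E\,m^{1}_{s+c'}(Dg)\le\mathbb E\,m^{2}_s(Dg)+\xi w\qquad\text{for all }s. \tag{6}
$$
Integrating over $[-2\ell,2\ell]$ and using (5) on both sides gives
$$
J_1(D^2)-J_2(D^2)\le(c'+4\ell\xi+2N^{-2})w .
$$
So it suffices to prove (6) with $(c',\xi)=(c,4\delta)$ for (i), and with $(c',\xi)=(c+\log K,0)$ for (ii).

**Part (i).** The matrix $T'=e^{-2\delta}T$ is a Euclidean contraction with $\|T'x\|_{(1)}\le e^c\|x\|_{(2)}$. Applying it to the minimizer shows that $m^1_{s+c}(T'x)\le m_s^2(x)$. The covariances of $Dg$ and $T'Dg$ differ by at most $(1-e^{-4\delta})w\le4\delta w$ in the trace norm. The Lipschitz bound after (3) now gives (6).

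**Part (ii).** For a norm $\nu$, define
$$
L(\nu)=\min_{Z\in\mathbb R^{n\times n}}\ \mathbb E\,\nu(Zg)^2+\|D-Z\|_F^2 .
$$
For any norm $\|\cdot\|$ we have
$$
\mathbb E\,m_s(Dg)\le L(e^{-s}\|\cdot\|),\qquad L(K^{-1}e^{-s}\|\cdot\|)\le\mathbb E\,m_s(Dg). \tag{7}
$$
For the first inequality, take $a=Zg$. For the second, apply (4) to $f(g)=a_s(Dg)$. The map $g\mapsto(D-Z)g$ is the $L^2$-projection of $Dg-f(g)$ onto linear maps, so $\|D-Z\|_F^2\le\mathbb E|Dg-f(g)|^2$.

We claim that
$$
\nu_1(Tx)\le\nu_2(x)\ \text{ for all }x\quad\Longrightarrow\quad L(\nu_1)\le L(\nu_2). \tag{8}
$$
Taking $\nu_1=K^{-1}e^{-s-c}\|\cdot\|_{(1)}$ and $\nu_2=K^{-1}e^{-s}\|\cdot\|_{(2)}$ in (8), and combining with (7), gives (6).

To prove (8), write $T=e^GT_-$, where $G=\mathrm{diag}(G_i)$, $G_i=\max\{\log t_i,0\}$ and $T_-=\mathrm{diag}(\min\{t_i,1\})$. Put $\phi(r)=L(\nu_1\circ e^{rG})$, a continuous function of $r$. Since $d_i=0$ when $t_i<1$, we have $\|D-T_-Z\|_F\le\|D-Z\|_F$ for every $Z$. Hence $\phi(1)\le L(\nu_2)$. It remains to show that $\phi$ is nondecreasing.

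Let $Z$ attain $\phi(r)$. Multiplying $Z$ on the right by an orthogonal matrix $O$ does not change the Gaussian term. Thus $O=I$ maximizes $\operatorname{tr}(DZO)$, and so $DZ$ is symmetric:
$$
d_iZ_{ik}=d_kZ_{ki}.
$$
If $G_i>G_k$, then $d_i>0$ and $d_i\ge d_k$. Hence $|Z_{ik}|\le|Z_{ki}|$.

For $h>0$, test $\phi(r-h)$ with $Z_h=e^{hG}Ze^{-hG}$. The vector $g$ has the same law as $e^{-hG}g$ plus an independent centered Gaussian vector. Jensen's inequality therefore gives
$$
\mathbb E\,\nu_1(e^{(r-h)G}Z_hg)^2=\mathbb E\,\nu_1(e^{rG}Ze^{-hG}g)^2\le\mathbb E\,\nu_1(e^{rG}Zg)^2 .
$$
The diagonal of $Z_h$ equals that of $Z$, so
$$
\|D-Z_h\|_F^2=\|D-Z\|_F^2+2h\sum_{G_i>G_k}(G_i-G_k)(Z_{ik}^2-Z_{ki}^2)+O(h^2).
$$
The sum is nonpositive. Thus $\phi(r-h)\le\phi(r)+O(h^2)$ as $h\downarrow0$, for every $r$. A continuous function whose lower left Dini derivative is everywhere nonnegative is nondecreasing. ∎

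### B.3 Proof of Proposition 12

Orthogonal changes of the whitened coordinates commute with the update step. So we may assume $\tilde A=\mathrm{diag}(\sigma_i)$. Then $B=\mathrm{diag}(\sigma_i^2)$ on both sides. In this proof, $X$ and $Y$ refer to the whitened norms.

Put $\Sigma_\pm=h_\pm(B)$ and $w=\operatorname{tr}(\Sigma_++\Sigma_-)$. For $x\ge0$,
$$
\frac x{1+x}\le\log(1+x)\le\big(1+\log(1+x)\big)\frac x{1+x}.
$$
By Lemma 10, $(\lambda/\sigma_i)^{2p}\le e^{4p\ell}$. Therefore
$$
w\le\Phi\le5p\ell\,w. \tag{9}
$$
Since $e^{2p\delta}\ge N^{40}$ and $\Phi\le N^3$, all $\sigma_i$ are at most $e^\delta\Lambda\le2\Lambda$.

**Comparison of the two norms.** Obtain $D_+^2$ from $\Sigma_+$ by setting the entries with $\sigma_i<e^{-\delta}\Lambda$ to zero. Obtain $D_-^2$ from $\Sigma_-$ by setting the entries with $\sigma_i>e^\delta\lambda$ to zero. Each removed entry is at most $N^{-40}$.

The matrix $T=e^\delta\tilde A/\Lambda$ has entries at most $e^{2\delta}$. Since $\Lambda\ge\kappa e^{\gamma/4}$, it satisfies $\|Tx\|_Y\le e^{\delta-\gamma/4}\|x\|_X$. Lemma 11(i) and $17\ell\delta+2N^{-2}\le\gamma/8$ give
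$$
J_Y(D_+^2)-J_X(D_+^2)\le-\tfrac\gamma8\operatorname{tr}D_+^2. \tag{10}
$$
Likewise,
$$
J_X(D_-^2)-J_Y(D_-^2)\le-\tfrac\gamma8\operatorname{tr}D_-^2. \tag{11}
$$
In Stage 1 this is trivial, as $D_-=0$. In the other stages, take $T=e^\delta\lambda\tilde A^{-1}$, which satisfies $\|Tx\|_X\le e^\delta\lambda\|x\|_Y$.

- In Stage 2, apply Lemma 11(ii) with $c=\delta-\gamma/4-\log K$.
- In Stage 3, $\Phi\le1$ implies $\sigma_i\ge e^{-\delta}\lambda$. So Lemma 11(i) applies with $c=\delta-\gamma/4$.

**First-order term.** On either side, apply (3) to $f=\mathbb E\,j(\cdot+\tau g)$. This gives
$$
\mathbb E\operatorname{tr}\big[S(y)(\Sigma_+-q(B)^2)\big]=J(\Sigma_++\tau^2I)-J(q(B)^2+\tau^2I).
$$
We have $\|q(B)^2-\Sigma_-\|_{\rm tr}\le N^{-9}$ and $n\tau^2\le N^{-9}$. Since $|S|\le\ell$ and $J$ is $\ell$-Lipschitz,
$$
\mathbb E\operatorname{tr}\big[S(y)(\Sigma_+-\Sigma_-)\big]=J(D_+^2)-J(D_-^2)+O(\ell N^{-9}).
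$$
Let $\bar S=S(y)\mathbf 1\{|y|^2\le N^5\}$. By (9), $\mathbb E|y|^2\le N^3$. So Markov's inequality shows that replacing $S(y)$ by $\bar S$ changes the last expectation by at most $\ell N^{-2}w$. Using (10), (11) and $2\ell N^{-2}\le\gamma/16$, we obtain
$$
\Delta:=\mathbb E\operatorname{tr}\big[(\bar S_Y-\bar S_X)(\Sigma_+-\Sigma_-)\big]\le-\tfrac\gamma{16}w+O(\ell N^{-9}).
$$

**Change of the potential.** After a step on side $X$, the squared singular values are the eigenvalues of $B^{1/2}e^{-\eta\bar S_X}B^{1/2}$. After a step on side $Y$, they are those of $B^{1/2}e^{\eta\bar S_Y}B^{1/2}$.

Apply Lemma 15 with $E=e^{\pm\eta\bar S}-I$. Here $|E|\le2\eta\ell\le1/(4p)$ and $|E\mp\eta\bar S|\le\eta^2\ell^2$. Averaging over the coin gives
$$
\mathbb E\,\Phi'\le\Phi+\tfrac12p\eta\Delta+65p^2\eta^2\ell^2w\le\Phi-\tfrac1{64}p\eta\gamma\,w+N^{-8},
$$
because $65p\eta\ell^2\le\gamma/64$ and $p\eta\ell\le1$. The claim follows from (9) and the definition of $\rho$. ∎

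### B.4 Proof of Theorem 5

We have $p=O(\ell^2/\gamma)$ and $1/\rho=O(\ell^5/\gamma^3)$. The number of steps is therefore $O(p\ell/\rho)=O(\ell^8/\gamma^4)$. For large $C_0$, both this number and $1/\rho$ are at most $N^5$.

When $\lambda>0$, we have $\Lambda/\lambda\le2K\kappa$. By Lemma 14, each step uses $O(p\ell^2\kappa)=O(\kappa\ell^4/\gamma)$ products. The total is $O(\kappa\mathcal L)$.

Each move of a threshold within Stage 1 or Stage 3 multiplies $\Phi$ by at most $e^\rho$. By Proposition 12, as long as $\Phi\le1$, a step followed by such a move increases $\Phi$ by at most $2N^{-8}$ in expectation. Stop the process when $\Phi$ first exceeds $1$ and apply Markov's inequality. If such a stage starts at $\Phi_0$, then $\Phi$ exceeds $1$ during the stage with probability at most $\Phi_0+2N^{-3}$.

*Stage 1.* Initially $\sigma_i\le\kappa\sqrt n$, so $\Phi_0\le n4^{-p}\le N^{-2}$. The stage ends with $\Phi\le1$, except with probability $2N^{-2}$.

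*Stage 2.* By Lemma 10, the stage then starts with $\Phi\le1+n(1+4p\ell)\le N^2$. The same stopping argument shows that $\Phi$ exceeds $N^3$ with probability at most $2/N$. Let $\mathcal E$ be the event that it does not. Iterating Proposition 12 gives
$$
\mathbb E[\Phi_{\rm end}\mathbf 1_{\mathcal E}]\le N^2e^{-\ell}+N^{-8}/\rho\le2N^{-3}.
$$
So the stage ends with $\Phi\le1/N$, except with probability $2/N+2N^{-2}$.

*Stage 3.* Starting from $\Phi\le1/N$, the stage ends with $\Phi\le1$, except with probability $1/N+2N^{-3}$.

The total failure probability is at most $4/N\le1/(10n)$. At the end, $\Phi\le1$ implies $e^{-\delta}\lambda\le\sigma_i\le\Lambda$, with $\lambda=e^{-\gamma/4}$ and $\Lambda=\kappa e^{\gamma/4}$. Finally, $e^{\gamma/2+\delta}\le1+\gamma$. ∎

### B.5 Proof of Corollaries 6 and 7

For Corollary 6, run Algorithm 4 and apply Chebyshev iteration to $\tilde A^\top\tilde A\tilde x=\tilde A^\top Q^{1/2}b$. Return $x=P^{-1/2}\tilde x$. After $2k+1$ products, the relative Euclidean error of $\tilde x$ is at most $2\exp(-2k/((1+\gamma)\kappa))$.

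By Lemma 10, passing to the relative error in $\|\cdot\|_X$ costs a factor of at most $N^{38}$. By (1), passing to the relative residual costs a further factor $\kappa\le N$. These factors add $O(\kappa\ell)$ products.

For Corollary 7, we may assume $\sqrt\kappa\le n$. Apply Theorem 5 to $A=H^{1/2}$, with $\|\cdot\|_X=\|\cdot\|$, $\|\cdot\|_Y=|\cdot|$, $Q_0=I$ and condition number $\sqrt\kappa$. By Example 3, steps on side $Y$ leave $Q=I$ unchanged, so they need no products. Steps on side $X$ use only $B=P^{-1/2}HP^{-1/2}$. Hence the algorithm needs only products with $H$. Take $\mu=e^{-\gamma/2-2\delta}$ and finish with Chebyshev iteration for $B$. ∎

### B.6 Proof of Theorem 13

Notation in this section is local. We first combine the resisting oracle of [18] with a tree of almost orthogonal frames.

**Lemma 16.** *Let $m,T\ge1$ be integers, $d=mT$ and $\zeta\in(0,1)$. Split $\mathbb R^d$ into $T$ levels of $m$ coordinates, and let $\Pi_j$ project onto the first $j$ levels. There are $n\le(2d/\zeta)^{O(1)}$ and a set $\mathcal U$ of $n\times d$ matrices with orthonormal columns, all with the same first $m$ columns, such that:*

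*(a) For all $U,U'\in\mathcal U$ there is $j$ with $|U'^\top U-\Pi_j|\le\zeta$.*

*(b) Let $C\in\mathbb R^{d\times d}$ be block tridiagonal with respect to the levels, and put $A_U=I+U(C-I)U^\top$. For every deterministic algorithm making $k<T$ products with $A_U$ or $A_U^\top$, there is $U\in\mathcal U$ for which its output $x$ satisfies $U^\top x=\Pi_{k+1}U^\top x$.*

*Proof.* Put $\alpha=\zeta/(4T)$ and $M=\lceil16d/\alpha^2\rceil$. Take a rooted tree with $T$ levels in which each inner node has $M$ children. Attach to each node $v$ a matrix $E_v\in\mathbb R^{n\times m}$ with orthonormal columns, so that $|E_v^\top E_{v'}|\le1/M$ for $v\ne v'$.

Independent uniformly random frames achieve this with positive probability for some $n=O(m^2M^2T\log(mM))$. Indeed, an inner product of independent uniform unit vectors exceeds $1/(mM)$ in modulus with probability at most $2e^{-n/(2m^2M^2)}$, and a union bound applies.

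Let $\mathcal U$ consist of all $U=[U_1,\dots,U_T]$ with orthonormal columns such that $U_1=E_{\rm root}$ and $|U_i-E_{v_i}|\le\alpha$ along some branch $v_1,\dots,v_T$. If the branches of $U$ and $U'$ share exactly $j$ nodes, every block of $U'^\top U-\Pi_j$ has norm at most $2\alpha+1/M\le\zeta/T$. This proves (a).

Now let $V$ be a subspace of dimension at most $2d$, with orthogonal projection $\Pi_V$. The frames of the children of a node, placed side by side, form a matrix of squared norm at most $2$. So some child $v$ has $\|\Pi_VE_v\|_F^2\le4d/M\le\alpha^2/4$. The polar factor of $(I-\Pi_V)E_v$ then has orthonormal columns in $V^\perp$ and lies within $\alpha$ of $E_v$.

At the $i$th query, use this to choose $U_{i+1}$ orthogonal to the first $i$ queries and to $U_1,\dots,U_i$. After the last query, choose the remaining blocks in the same way, and also orthogonal to the output. The $i$th query is then orthogonal to all blocks after $U_i$. Since $C$ is block tridiagonal, the answer to it depends only on $U_1,\dots,U_{i+1}$. So all answers are consistent with the final $U$, which proves (b). ∎

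**Part (i).** Let $r\ge2$, $T=2^r$, $m=r+1$ and $\zeta=1/(2d^2)$. For $z\in\mathbb R^T$, define $(\partial z)_i=z_i-z_{i-1}$ with $z_0=0$, and put
$$
[z]_i=\max\{\|\partial z\|_1,\ 2^{-i}\|z\|_1\},\qquad i=0,\dots,r .
$$
These norms satisfy
$$
\|z\|_1\le[z]_0\le2\|z\|_1,\qquad[z]_r=\|\partial z\|_1,\qquad[z]_{i+1}\le[z]_i\le2[z]_{i+1}.
$$
Write $z\in\mathbb R^d$ as $(z^0,\dots,z^r)$ with $z^i\in\mathbb R^T$. Level $j$ consists of the $j$th entries of these vectors. Define
$$
[z]=\max_i\,[z^i]_i,\qquad Cz=(\partial z^r,z^0,\dots,z^{r-1}).
$$
The matrix $C$ is block tridiagonal, and $C^{-1}z=(z^1,\dots,z^r,\partial^{-1}z^0)$. The relations above give $[C^{\pm1}z]\le2[z]$. Since $\|z^i\|_\infty\le\|\partial z^i\|_1$, we also have
$$
[\Pi_jz]\le2[z],\qquad|z|/d\le\|z\|_\infty\le[z]\le2d|z| .
$$

On $\mathbb R^n$, define the norm
$$
\|x\|=\max\Big\{\sup_{U\in\mathcal U}[U^\top x],\ |x|/d\Big\}.
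$$
By Lemma 16(a), $\|Uz\|\le2[z]+2d^2\zeta[z]=3[z]$. Since $A_U^{\pm1}=I+U(C^{\pm1}-I)U^\top$, it follows that $\|A_U^{\pm1}x\|\le10\|x\|$. Thus $A=10A_U$ satisfies (1) with $\kappa=100$.

Let $b=10\,U(e_1,0,\dots,0)$, which does not depend on $U$. The solution is $x^*=Uz^*$, where $z^*=(0,\dots,0,\mathbf 1)$. Since $[z^*]=1$, we have $\|x^*\|\le3$.

If the algorithm makes at most $T-2$ products, Lemma 16(b) gives a $U$ for which the last level of $U^\top x$ vanishes. Then
$$
\|x-x^*\|\ge[U^\top x-z^*]\ge1\ge\tfrac13\|x^*\| .
$$
As $T\le n\le T^{O(1)}$, this proves (i).

**Part (ii).** Put $r=\kappa/16\ge2$ and $\theta=1-1/r$. Take $m=1$, $T=\lceil r\log(1/\varepsilon)\rceil+2$ and $\zeta=(10r)^{-1/2}$. Let $C$ be the symmetric tridiagonal matrix of the quadratic form
$$
C(z)=z_1^2+r\sum_{i<T}(z_{i+1}-\theta z_i)^2 .
$$
Then $C\preceq5rI$. Write
$$
z_j=\theta^{j-1}z_1+\sum_{i<j}\theta^{j-1-i}(z_{i+1}-\theta z_i).
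$$
Cauchy–Schwarz, Young's convolution inequality and $r(1-\theta^2)\ge1$ give
$$
z_j^2\le C(z),\qquad|z|^2\le2r\,C(z). \tag{12}
$$
In particular, $C(\Pi_jz)\le C(z)+rz_j^2\le2rC(z)$.

Let $H_U=A_U$, and write $H_U(x)=x^\top H_Ux$. For $U,U'\in\mathcal U$, Lemma 16(a) and (12) give
$$
H_{U'}(Uz)\le|z|^2+2C(\Pi_jz)+10r\zeta^2|z|^2\le8rC(z).
$$
Write $x=Uz+x_\perp$ with $U^\top x_\perp=0$, so that $H_U(x)=C(z)+|x_\perp|^2$. Then
$$
H_{U'}(x)\le16rC(z)+10r|x_\perp|^2\le\kappa H_U(x).
$$
Hence every $H_U$ satisfies (2) for the norm given by $\|x\|^2=\kappa^{-1}\sup_{U\in\mathcal U}H_U(x)$.

Take $b=Ue_1$. The solution is $x^*=Uz^*$ with $z_j^*=\theta^{j-1}$, and $H_U(x^*)=1$. Suppose the algorithm makes $k$ products with $k+1<\frac r2\log(1/\varepsilon)$. By Lemma 16(b), there is $U$ with $(U^\top x)_{k+2}=0$. By (12) and $\log(1/\theta)\le2/r$,
$$
H_U(x-x^*)\ge C(U^\top x-z^*)\ge\theta^{2(k+1)}>\varepsilon^2 .
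$$
This proves (ii). ∎
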